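# The growth of the similarity constant of polynomially bounded matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $c>1$. Let $\sigma(c,N)$ be the least number such that every $N\times N$ matrix $T$ satisfying $\|P(T)\|\le c\|P\|_\infty$ for all polynomials $P$ is conjugated to a contraction by some $S$ with $\|S\|\|S^{-1}\|\le\sigma(c,N)$. The results of Pisier and Bourgain place $\sigma(c,N)$ between multiples of $\sqrt{\log N}$ and $\log N$. We prove that
$$\sigma(c,N)=\log N\cdot e^{-\Theta_c(\log^*N)},$$
where $\log^*$ is the iterated logarithm. The proof also improves Peller's logarithmic estimate for power bounded operators. Finally, we construct a polynomially bounded operator which is not quasisimilar to a contraction.

**Contents**

§0. Introduction
§1. Main results
§2. Triangular matrices
§3. Martingales
§4. Proof of Theorem 1.1
§5. Quasisimilarity

## §0. Introduction

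Let $T$ be an operator on a Hilbert space $H$. For a polynomial $P=\sum P_kz^k$ with square matrices as coefficients, put
$$P(T)=\sum P_k\otimes T^k,\qquad \|P\|_\infty=\sup_{|z|=1}\|P(z)\|.$$
We write $\|u_T\|$ for the supremum of $\|P(T)\|$ over scalar polynomials with $\|P\|_\infty\le1$, and $\|u_T\|_{cb}$ for the same supremum over matrix polynomials of all sizes. The operator is *polynomially bounded* when $\|u_T\|<\infty$. The second quantity has the following meaning.

**Theorem 0.1** (Paulsen [Pa]). *We have $\|u_T\|_{cb}=\inf\{\|S\|\|S^{-1}\| : \|S^{-1}TS\|\le1\}$, and the infimum is attained when it is finite.*

Halmos [Ha] asked whether every polynomially bounded operator is similar to a contraction. Pisier [Pi1] answered this by producing, for each $c>1$, an operator with $\|u_T\|\le c$ and $\|u_T\|_{cb}=\infty$. Other proofs were given by Kislyakov [Ki], McCarthy [Mc], and Davidson and Paulsen [DP]. The extent of this failure is measured by
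$$\sigma(c,N)=\sup\{\|u_T\|_{cb} : T\in M_N,\ \|u_T\|\le c\}.$$
The known estimates are
$$K^{-1}(c-1)\sqrt{\log N}\le\sigma(c,N)\le Kc^4\log N.\tag{0.1}$$
The left one is the quantitative form of Pisier's theorem [Pi1, §4], and the right one is due to Bourgain [Bo]. The sharpness of Bourgain's bound is left open in [Pi1], and I know of no later improvement of the order of either side.

One can restrict the degree instead of the dimension. If $\sup_k\|T^k\|\le c$, Peller's estimate [Pe] gives
$$\|P(T)\|\le Kc^2\log N\,\|P\|_\infty\qquad(\deg P\le N).\tag{0.2}$$
Power bounded operators with growth $(\log N)^\alpha$ are known for each $\alpha<1$ (see [Sc]). They are built from conditional bases and are not polynomially bounded.

We show that neither side of (0.1) is sharp. Bourgain's bound is too large, but only by a factor exponential in $\log^*N$.

We also strengthen Pisier's theorem qualitatively. Write $T\prec C$ if $XT=CX$ for some injective $X$ with dense range. The two operators are *quasisimilar* if $T\prec C\prec T$. Bercovici and Prunaru [BP] proved that a polynomially bounded $T$ always satisfies $C_1\prec T\prec C_2$ for some contractions $C_1,C_2$. Müller and Tomilov [MT] found a power bounded operator which is not quasisimilar to a contraction. Kérchy [Ke, Question 19] asks whether every polynomially bounded operator is quasisimilar to a contraction. The answer is negative.

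**Notation.** Logarithms are to base 2, and $\log^*x$ is the number of times $\log$ must be applied to $x$ to reach a number $\le1$. The letter $K$ denotes numerical constants which may change from line to line. Matrices are indexed from $0$. A matrix $[a_{ij}]$, possibly with matrix entries, is *triangular* if $a_{ij}=0$ for $i<j$, and *strictly triangular* if $a_{ij}=0$ for $i\le j$. On any matrix algebra, $\tau$ is the normalized trace and $\|x\|_2=\tau(x^*x)^{1/2}$. Identity factors in tensor products are often omitted.

## §1. Main results

Let $\rho(c,N)$ be the supremum of $\|P(T)\|$ over all operators with $\|u_T\|\le c$ and all matrix polynomials of degree at most $N$ with $\|P\|_\infty\le1$. Put
$$\omega_c(N)=\log N\cdot\exp\Big(-\frac{\log^*N}{3600\,c^4}\Big).$$

**Theorem 1.1.** *There is a numerical constant $K$ such that, for all $c>1$ and $N\ge2$,*
$$\Big(\frac{c-1}{Kc}\Big)^{2\log^*N}\log N\ \le\ \sigma(c,N)\ \le\ Kc^4\,\omega_c(N).$$
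*The same lower bound holds for $\rho(c,N)$, and $\rho(c,N)\le Kc^2\omega_c(N)$.*

Thus $\sigma(c,N)=o(\log N)$, however large $c$ is. On the other hand, however close $c$ is to 1, $\sigma(c,N)$ eventually exceeds $\log N/\log\log\cdots\log N$, for any fixed number of logarithms in the denominator.

The upper bounds come from the following improvement of (0.2), which is new for scalar polynomials too, as far as I know.

**Theorem 1.2.** *Suppose that $\sup_{k\ge0}\|T^k\|\le c$. Let $k_0\ge1$ and $N\ge2$ be real, and let $P=\sum_{k_0\le k\le k_0N}P_kz^k$ be a matrix polynomial. Then*
$$\|P(T)\|\le Kc^2\,\omega_c(N)\,\|P\|_\infty .$$

**Theorem 1.3.** *For each $c>1$ there is an operator $T$ on $\ell_2$ with $\|u_T\|\le c$ and the following property. If $C$ is a contraction and $X,Y$ are bounded operators with $XT=CX$ and $TY=YC$, then $YX=0$. In particular, $T$ is not quasisimilar to a contraction.*

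**Remark 1.4.** Theorem 1.1 shows that $\log\big(\log N/\sigma(c,N)\big)$ has the exact order $\log^*N$. It does not determine the coefficient of $\log^*N$ as a function of $c$.

## §2. Triangular matrices

In Pisier's example a shift feeds a backward shift. We insert between them $n$ copies of an example already constructed, running at $n$ different time scales, and then iterate. Each step exponentiates the length and loses only a constant factor in the ratio of the similarity constant to the logarithm of the length. This is the source of $\log^*$ in the lower bound.

A *chain* of *length* $N$, *depth* $q$ and *size* at most $S$ consists of the following data, for $0\le j\le i<N$:

- Hilbert spaces $H_j=H_j^0\oplus\dots\oplus H_j^q$ of dimension at most $S$;
- operators $u_{ij}:H_j\to H_i$ with $u_{jj}=1$ and $u_{ki}u_{ij}=u_{kj}$, whose blocks $u_{ij}^{p'p}:H_j^p\to H_i^{p'}$ vanish for $p'<p$;
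- an integer $d\le S$, and contractions $x_j:\mathbb C^d\to H_j^0$ and $y_i:H_i^q\to\mathbb C^d$.

We call the upper index $p$ the *grade*. The chain is *$D$-bounded* if, for all $p\le p'$ and all triangular $a\in M_N(M_D)$,
$$\big\|[a_{ij}\otimes u_{ij}^{p'p}]\big\|\le3^{p'-p}\|a\|.\tag{2.1}$$
This property passes to smaller $D$, and it implies $\|u_{ij}^{p'p}\|\le3^{p'-p}$.

The *transfer matrix* is the strictly triangular $f\in M_N(M_d)$ with $f_{ij}=y_iu_{ij}^{q0}x_j$ for $i>j$. The *gain* is the maximum of $|\tau(a^*f)|$ over strictly triangular contractions $a\in M_N(M_d)$.

**Lemma 2.1.** *Take a $1$-bounded chain with gain $g$. Let $c>1$ and $\gamma=(c-1)/(3c)$. There is a weighted shift $T$ on $\bigoplus H_j$ with $\|u_T\|\le c$, and a matrix polynomial $P$ of degree less than $N$, such that $\|P\|_\infty\le1$ and $\|P(T)\|\ge\gamma^qg$.*

**Proof.** Let $\hat u_{ij}$ have the blocks $\gamma^{p'-p}u_{ij}^{p'p}$, and let $T$ act on $H_j$ as $\hat u_{j+1,j}$ (as $0$ on $H_{N-1}$). For a scalar polynomial $Q$ we have $Q(T)=[Q_{i-j}\hat u_{ij}]$, and the Toeplitz matrix $[Q_{i-j}]$ has norm at most $\|Q\|_\infty$. Grouping the blocks according to $r=p'-p$, we get
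$$\|Q(T)\|\le\sum_{r\ge0}(3\gamma)^r\|Q\|_\infty=c\|Q\|_\infty.$$

Let $a$ realize the gain, and put $P(z)=[\bar a_{ij}z^{i-j}]$, where the bar is entrywise conjugation. Then $\|P\|_\infty=\|a\|\le 1$, and $[\bar a_{ij}\otimes\hat u_{ij}]$ is a compression of $P(T)$. The vectors $(Nd)^{-1/2}(\sum_se_s\otimes x_je_s)_j$ and $(Nd)^{-1/2}(\sum_se_s\otimes y_i^*e_s)_i$ have norm at most 1. The coefficient of the compression between them is $\gamma^q\tau(a^*f)$. ∎

We need isometries whose ranges overlap heavily but appear orthogonal when tested with coefficients of a prescribed size. Random unitaries are already used in [Pi1, §4], where the idea is attributed to Junge.

**Lemma 2.2.** *There is an integer $K_1\ge 1$ with the following property. Let $J,\Delta\ge1$ and $m\ge J^2$ be integers, and put $v=4m^2\Delta^2$. There are isometries $V_\alpha:\mathbb C^v\to\mathbb C^{mv}$, indexed by $\alpha=(\iota,\mu)$ with $0\le\iota<J$ and $0\le\mu<m$, such that $\sum_\mu V_{(\iota,\mu)}V_{(\iota,\mu)}^*=1$ for each $\iota$, and*
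$$\big\|[1_{\alpha\ne\beta}\,b_{\alpha\beta}\otimes V_\alpha^*V_\beta]\big\|\le K_1Jm^{-1/2}\|b\|\qquad\big(b\in M_{Jm}(M_\Delta)\big).$$

**Proof.** Let $Y_k$ be independent $v\times v$ matrices with independent complex Gaussian entries of variance $1/v$. Let $a_k$ be square matrices with $\sum a_k^*a_k\le1$ and $\sum a_ka_k^*\le1$. An inequality of Haagerup and Thorbjørnsen [HT, §2] (see also [Pi2]) states that
$$\mathbb E\,\tau\Big(\Big|\sum a_k\otimes Y_k\Big|^p\Big)\le\mathbb E\,\tau(|Y_1|^p)\qquad(p\text{ an even integer}).$$
Take $p=2v$, and recall the standard bound $\mathbb E\|Y_1\|^{2v}\le K^{2v}$. If the $a_k$ have size at most $v$, we obtain $\mathbb E\|\sum a_k\otimes Y_k\|^{2v}\le K_0^{2v}$ for a numerical constant $K_0$.

For $b\in M_m(M_\Delta)$ and $U\in M_m(M_v)$, put $b*U=[b_{\mu\nu}\otimes U_{\mu\nu}]$. Let $G=m^{-1/2}[Y_{\mu\nu}]$. If $\|b\|\le1$, the preceding bound applies to the coefficients $e_{\mu\nu}\otimes b_{\mu\nu}$ and gives
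$$\mathbb E\|b*G\|^{2v}\le(K_0m^{-1/2})^{2v}.$$

We pass to unitaries as in [MP]. In the polar decomposition $G=U|G|$, the unitary $U$ is Haar distributed and independent of $|G|$, and $\mathbb E|G|$ is a scalar. This scalar is at least $2^{-1/2}$ by Hölder's inequality, because $\mathbb E\tau(|G|^2)=1$ and $\mathbb E\tau(|G|^4)=2$. The inequalities of Jensen and Markov yield
$$\mathbb P\big(\|b*U\|>3K_0m^{-1/2}\big)\le4^{-v}.$$
The unit ball of $M_{m\Delta}$ has a $\frac12$-net with at most $25^{m^2\Delta^2}$ points. Hence the map $b\mapsto b*U$ has norm at most $6K_0m^{-1/2}$, outside an event of probability at most $(25/256)^{m^2\Delta^2}<1/m$.

Take $J$ independent Haar unitaries $U_\iota$. With positive probability, the last bound holds for all the $U_\iota^*U_{\iota'}$ with $\iota\ne\iota'$. Let $V_{(\iota,\mu)}$ be the $\mu$-th block column of $U_\iota$. The matrix in the statement then consists of $J\times J$ blocks. Those on the diagonal vanish, and the others have norm at most $6K_0m^{-1/2}\|b\|$. ∎

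For $N\ge2$, set
$$R=64N^6,\qquad m=(K_1N^2R)^2,\qquad B=B(N)=NRm.$$
Then $B\le N^A$ for a numerical constant $A$.

**Proposition 2.3.** *Let $1\le n\le N$, $D\ge1$ and $3^q\le N$. Suppose there is a $DB^n$-bounded chain of length $N$, depth $q$, size at most $S$ and gain $g\ge1/2$. Then there is a $D$-bounded chain of length $B^n$, depth $q+2$, size at most $(DB^nS)^7$ and gain at least $ng/2$.*

**Proof.** *(a) Digits.* Apply Lemma 2.2 with $J=NR$ and $\Delta=DB^nS$. Identify the indices $\alpha$, in lexicographic order, with the digits $0,\dots,B-1$, and put $[\alpha]=\lfloor\alpha/(Rm)\rfloor\in\{0,\dots,N-1\}$. Then
$$\sum_{[\alpha]=i}V_\alpha V_\alpha^*=R,\qquad\big\|[1_{\alpha\ne\beta}\,b_{\alpha\beta}\otimes V_\alpha^*V_\beta]\big\|\le\frac{\|b\|}n\quad\big(b\in M_B(M_\Delta)\big).\tag{2.2}$$
Let $\mathcal K=\mathbb C^d\otimes\mathbb C^v$ and $\tilde H_\alpha=H_{[\alpha]}\otimes\mathbb C^{mv}$, and put
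$$\tilde u_{\alpha\beta}=u_{[\alpha][\beta]}\otimes1,\qquad\tilde x_\beta=x_{[\beta]}\otimes V_\beta,\qquad\tilde y_\alpha=y_{[\alpha]}\otimes V_\alpha^*.$$

Write $0\le j<B^n$ as $j=\sum_{l=1}^nj_lB^{l-1}$, and let $j_{<l}$ be its residue modulo $B^{l-1}$. For $0\le l\le n$, let $I_l(j)$ be the interval formed by the $B^l$ integers which share the digits $j_{l+1},\dots,j_n$. For $i>j$, let $l(i,j)$ be the largest $l$ with $i_l\ne j_l$.

*(b) The new chain.* Put $H_j'=E_j\oplus\bigoplus_{l=1}^nG_j^l\oplus F_j$, where
$$E_j=\ell_2\{0\le s\le j\}\otimes\mathcal K,\qquad G_j^l=\mathbb C^{B^{l-1}}\otimes\tilde H_{j_l},\qquad F_j=\ell_2\{j\le t<B^n\}\otimes\mathcal K.$$
The space $E_j$ has grade $0$ and $F_j$ has grade $q+2$. In $G_j^l$ the old grades are raised by 1. Define $\xi_j^l:E_j\to G_j^l$ and $\eta_j^l:F_j\to G_j^l$ by
$$\xi_j^l(e_s\otimes k)=1_{s\in I_{l-1}(j)}\,e_{s_{<l}}\otimes\tilde x_{j_l}k,\qquad\eta_j^l(e_t\otimes k)=1_{t\in I_{l-1}(j)}\,e_{t_{<l}}\otimes\tilde y_{j_l}^*k.$$
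For $i>j$ and $l=l(i,j)$, define
$$u_{ij}'(e,g^1,\dots,g^n,\phi)=\big(e,\ 0,\dots,0,\ h,\ g^{l+1},\dots,g^n,\ P_{F_i}\phi+(\eta_i^{l})^*h\big),$$
where $h=\tilde u_{i_lj_l}(g^l+\xi_j^le)$ stands in the place of $g^l$. These maps do not lower the grade.

Let $k>i>j$, $l=l(i,j)$ and $l'=l(k,i)$, so that $l(k,j)=\max(l,l')$. We have two identities:

- on $E_j$, the map $\xi_i^{l'}$ equals $\xi_j^{l'}$ if $l'>l$, and vanishes if $l'\le l$;
- the map $P_{F_k}(\eta_i^l)^*$ equals $(\eta_k^l)^*$ if $l'<l$, and vanishes if $l'\ge l$.

They give $u_{ki}'u_{ij}'=u_{kj}'$ in each of the cases $l'>l$, $l'=l$ and $l'<l$.

Let $x_j':\mathcal K\to E_j$ be the inclusion at $s=j$, and let $y_i':F_i\to\mathcal K$ be the coordinate $t=i$. Both $\dim\mathcal K$ and $\dim H_j'$ are at most $3B^{2n}Sv\le(DB^nS)^7$.

*(c) Boundedness.* Let $a\in M_{B^n}(M_D)$ be a triangular contraction. We estimate the blocks of $[a_{ij}\otimes u_{ij}']$.

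The blocks $E\to E$ and $F\to F$ are direct sums, over $s$ or $t$, of compressions of $a$. They are therefore contractions.

The block $G\to G$ is the direct sum, over $l$ and over the intervals $I$ of the form $I_l(\cdot)$, of the operators $[a_{ij}\otimes\tilde u_{i_lj_l}]_{i,j\in I}$. When the $j\in I$ are grouped according to $[j_l]$, the compression of $a$ to $I$ becomes a triangular element of $M_N(M_{D'})$ with $D'\le DB^n$. So (2.1) for the old chain gives the required bounds.

Now consider the block from $E$ to the part of $G$ of old grade $p$. A vector in its domain is a family $z=(z_{j,s})_{s\le j}$ in $\mathbb C^D\otimes\mathcal K$. Put $z_{j,s}=0$ for $j<s$, and $z^s=(z_{j,s})_j$.

Fix $l$, an interval $I$ of the form $I_l(\cdot)$, and $0\le r<B^{l-1}$. Cut $I$ into $B$ consecutive intervals $I^\beta$ of length $B^{l-1}$, and let $s(\beta)$ be the element of $I^\beta$ congruent to $r$ modulo $B^{l-1}$. Put
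$$\zeta_\beta=z^{s(\beta)}|_{I^\beta},\qquad \mathbf a_{\alpha\beta}=1_{\alpha>\beta}\,1_{I^\alpha}\,a\,1_{I^\beta},\qquad Z=[\mathbf a_{\alpha\beta}\otimes u^{p0}_{[\alpha][\beta]}x_{[\beta]}].$$
Then $\|\mathbf a\|\le2$, so $\|Z\|\le2\cdot3^p$. The component of the image of $z$ indexed by $(l,I,r)$ is $\big(\sum_\beta(Z_{\alpha\beta}\otimes V_\beta)\zeta_\beta\big)_\alpha$. By (2.2) with $b=Z^*Z$, its squared norm is
$$\sum_{\beta,\beta'}\big\langle\big((Z^*Z)_{\beta'\beta}\otimes V_{\beta'}^*V_\beta\big)\zeta_\beta,\zeta_{\beta'}\big\rangle\le9^p\sum_{\alpha,\beta}\|\mathbf a_{\alpha\beta}\zeta_\beta\|^2+\frac{4\cdot9^p}n\sum_\beta\|\zeta_\beta\|^2.\tag{2.3}$$

Sum (2.3) over $(l,I,r)$. The last terms contribute at most $4\cdot9^p\|z\|^2$. The first terms contribute
$$9^p\sum_s\sum_l\|(Q_l-Q_{l-1})\,a\,Q_{l-1}z^s\|^2,$$
where, for a given $s$, $Q_l$ is the projection onto the indices in $I_l(s)\cap[s,\infty)$. Since $a$ is triangular,
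$$(Q_l-Q_{l-1})aQ_{l-1}z^s=(Q_l-Q_{l-1})az^s-(Q_l-Q_{l-1})a(Q_l-Q_{l-1})z^s.$$
So the sum over $l$ is at most $4\|z^s\|^2$. The block therefore has norm at most $\sqrt8\cdot3^p\le3^{p+1}$.

The adjoint of the block from old grade $p$ to $F$ has the same form, with the order of the indices reversed and $(y_iu_{ij}^{qp})^*$ in place of $u_{ij}^{p0}x_j$. The same proof bounds it by $3^{q-p+1}$.

Finally, the block $E\to F$ is a sum of $n$ terms, one for each $l$. Each term is a direct sum over $(I,r)$ of restrictions of
$$[\mathbf a_{\alpha\beta}\otimes y_{[\alpha]}u^{q0}_{[\alpha][\beta]}x_{[\beta]}\otimes V_\alpha^*V_\beta]$$
to certain rows and columns. By (2.1) and (2.2), each term has norm at most $2\cdot3^q/n$. The total is at most $2\cdot 3^q\le 3^{q+2}$. The new chain is thus $D$-bounded.

*(d) The gain.* Let now $a\in M_N(M_d)$ be a strictly triangular contraction with $\tau(a^*f)=g$. Define
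$$\mathcal V:\mathbb C^B\otimes\mathcal K\to\mathbb C^N\otimes\mathbb C^d\otimes\mathbb C^{mv},\qquad\mathcal V(e_\beta\otimes k)=R^{-1/2}e_{[\beta]}\otimes(1\otimes V_\beta)k.$$
By (2.2), $\mathcal V\mathcal V^*=1$. So $\Pi=\mathcal V^*\mathcal V$ is a projection, and its diagonal entries $\Pi_{\beta\beta}$ all equal $R^{-1}$. Put
$$\tilde a=\mathcal V^*(a\otimes1)\mathcal V,\qquad\tilde f=R\,\mathcal V^*(f\otimes1)\mathcal V=[f_{[\alpha][\beta]}\otimes V_\alpha^*V_\beta].$$
Since $B=NRm$ and $\|f\|\le N3^q\le N^2$, we have
$$\tau(\tilde a^*\tilde f)=g,\qquad\|\tilde f\|_2\le R^{1/2}N^2.$$

Identify $\mathbb C^{B^n}$ with $(\mathbb C^B)^{\otimes n}$. Let $\Pi_l,\tilde a_l,\tilde f_l$ be the copies of $\Pi,\tilde a,\tilde f$ acting on the $l$-th digit and on $\mathcal K$. Set
$$w_l=(1-\Pi_1)\cdots(1-\Pi_{l-1}),\qquad a'=\sum_{l=1}^nw_l\tilde a_lw_l^*.$$
We have $\tilde a_l=\Pi_l\tilde a_l\Pi_l$ and
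$$\sum_lw_l\Pi_lw_l^*=\sum_l(w_lw_l^*-w_{l+1}w_{l+1}^*)\le1.$$
Hence $\|a'\|\le1$ by the Cauchy–Schwarz inequality.

Since $w_l$ acts trivially on the digits $\ge l$, the term $w_l\tilde a_lw_l^*$ is supported on the entries $(i,j)$ with $i>j$, $l(i,j)=l$ and $[i_l]>[j_l]$. Thus $a'$ is strictly triangular. On these entries the new transfer matrix $f'$ agrees with $\tilde f_l$, so
$$\tau(a'^*f')=\sum_l\tau\big((w_l\tilde a_lw_l^*)^*\tilde f_l\big).$$

For $k<l$, taking the trace over the $l$-th digit gives $\|\Pi_k\Pi_l\|_2^2=\tau(\Pi_k\Pi_l)=R^{-2}$. As $1-w_l=\sum_{k<l}w_k\Pi_k$, it follows that
$$\|w_l\tilde a_lw_l^*-\tilde a_l\|_2\le2\|(1-w_l)\Pi_l\|_2\le2n/R.$$
Each term of the sum therefore differs from $g$ by at most $2nN^2R^{-1/2}\le1/4\le g/2$. The new gain is at least $ng/2$. ∎

**Corollary 2.4.** *Let $M\ge2$ be real and $s=\log^*M$. There is a $1$-bounded chain of length at most $M$, depth at most $2s$, size at most $M^{21^s}$ and gain at least $(8A)^{-s}\log M$.*

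**Proof.** Put $N_0=2$, $g_0=1/2$, $N_{k+1}=B(N_k)^{N_k}$ and $g_{k+1}=N_kg_k/2$. Then $9^k\le N_k$, $g_k\ge1/2$, and
$$\log^*N_k\ge k+1,\qquad g_k\ge\tfrac12(2A)^{-k}\log N_k.$$

For every $D$ there is a $D$-bounded chain of length $N_k$, depth $2k$, size at most $(DN_k)^{21^k}$ and gain at least $g_k$. For $k=0$, take all spaces equal to $\mathbb C$ and all maps equal to 1. The induction step is Proposition 2.3 with $n=N_k$, applied to a $DN_{k+1}$-bounded chain, since $7(1+2\cdot21^k)\le21^{k+1}$.

Choose $k$ with $N_k\le M<N_{k+1}$, so that $k+1\le s$. If $M<B(N_k)$, then $\log M\le A\log N_k$, and the chain of length $N_k$ with $D=1$ suffices. Otherwise apply Proposition 2.3 once more, with $D=1$ and the largest $n$ such that $B(N_k)^n\le M$. The size is at most $M^{21^{k+1}}$. Since $\log M\le2An\log N_k$, the gain is at least $\frac14(2A)^{-k-1}\log M$. ∎

## §3. Martingales

In this section we prove Theorem 1.2. Fix $T\in B(H)$ with $\sup_{k\ge0}\|T^k\|\le c$. The estimate (0.2) comes from adding $\log N$ dyadic contributions. We show that a fixed proportion of the bound can be saved whenever the number of contributions increases by three exponentials.

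Consider the algebra $M_{2^r}(M_d)$, acting on functions $X:\{0,\dots,2^r-1\}\to\mathbb C^d\otimes H$ with the $\ell_2$ norm. For $0\le m\le r$, let $[s_m(j),t_m(j))$ be the dyadic interval of length $2^m$ containing $j$. Let $\mathcal D_m$ be the algebra of matrices which are block diagonal with respect to these intervals, and let $\mathbb E_m$ be the trace preserving conditional expectation onto $\mathcal D_m$.

For a matrix $b$ and $m<r$, let $b_m$ be obtained by keeping only the entries $(i,j)$ with $j$ in the left half and $i$ in the right half of one dyadic interval of length $2^{m+1}$. For these entries $t_m(j)=s_m(i)$. Clearly $\|b_m\|\le\|b\|$. For triangular $a$, the $a_m$ are martingale differences:
$$a_m=\mathbb E_{m+1}a-\mathbb E_ma.\tag{3.1}$$

For $p\le m$, put $(R_{mp}X)(j)=T^{t_m(j)-t_p(j)}X(j)$. This operator has norm at most $c$ and commutes with $\mathcal D_p$.

Let $J\subset[0,r)$ be an interval of integers, which we call *levels*. A family $(X_m)_{m\in J}$ is *forward* if $X_m=R_{mp}X_p$ for $p\le m$. A family $(Y_m)_{m\in J}$ is *backward* if $Y_m(i)=(T^*)^{s_p(i)-s_m(i)}Y_p(i)$ for $p\le m$. Write $|X|=\max_m\|X_m\|$.

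Let $\kappa(L)$ be the least constant such that
$$\Big|\sum_{m\in J}\langle a_mX_m,Y_m\rangle\Big|\le\kappa(L)\,L\,\|a\|\,|X|\,|Y|\tag{3.2}$$
for all $r$ and $d$, all $J$ of length $L$, all triangular $a$, all forward $X$ and all backward $Y$. Then $\kappa(L)\le1$, and $\kappa(L')\le\kappa(L)$ when $L$ divides $L'$.

**Proposition 3.1.** *Let $\delta=1/(1200c^4)$. For each $L\ge1$ there is an integer $n=n(L)\ge2L^2$ such that*
$$\kappa(n)\le(1-\delta)\max\big(\kappa(L),1/L\big).$$
*Moreover $\log\log\log n(L)\le L$ whenever $L\ge K_2c$, where $K_2$ is a numerical constant.*

**Proof.** Put $\kappa=\max(\kappa(L),1/L)$, and
$$\theta=\frac1{100c^4},\qquad\eta=\frac{\theta^2}{L^22^L},\qquad W=L\Big\lceil\frac{2\cdot10^4c^4}\eta\Big\rceil,$$
$$\varepsilon=\frac1{20cW},\qquad\nu=\Big\lceil\frac{12c^2}{\varepsilon^2}\Big\rceil,\qquad n=40LW\,3^\nu.$$
Since $\log n\le Kc^{28}L^64^L$, the last assertion holds.

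Take $a,X,Y$ as in (3.2) on an interval of levels $[o,o+n)$, with $\|a\|,|X|,|Y|\le1$. For a subinterval $J$ put $\Lambda(J)=\sum_{m\in J}\langle a_mX_m,Y_m\rangle$. All the subintervals used below have length divisible by $L$, so $|\Lambda(J)|\le\kappa|J|$. For $o\le p\le\min J$ put
$$\psi_{p,J}=\frac1{\kappa|J|}\sum_{m\in J}R_{mp}^*a_m^*Y_m.$$
Applying (3.2) to the forward families $(R_{mp}Z)_m$ shows that $\|\psi_{p,J}\|\le c$.

*Step 1. Choice of a scale.* Divide $[o,o+n)$ into thirds, and repeat this until $\nu$ divisions have been made. The vectors $\psi_{o,J}$ form a martingale on the resulting tree, and it is bounded by $c$. If $J$ has the consecutive thirds $J^-,J^0,J^+$, the mean square of the martingale increment at $J$ is at least $\frac16\|\psi_{o,J^+}-\psi_{o,J^-}\|^2$.

Since increments are orthogonal, there is a generation in which the average of $\|\psi_{o,J^+}-\psi_{o,J^-}\|^2$ is at most $6c^2/\nu$. At least half of the intervals $J$ of this generation satisfy
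$$\|\psi_{o,J^+}-\psi_{o,J^-}\|\le\varepsilon.\tag{3.3}$$
As $\delta=\theta/12$, it suffices to prove that each of these satisfies
$$|\Lambda(J)|\le(1-\theta/6)\kappa|J|.\tag{3.4}$$

Fix such a $J$. If $|\Lambda(J^+)|\le\kappa|J^+|/2$, then (3.4) is clear, so assume the contrary. Cut $J^0$ into windows of length $W$, and let $[p_0,p_1)$ be one of them. With $\psi=\psi_{p_1,J^+}$, our assumption gives
$$|\langle X_{p_1},\psi\rangle|\ge1/2.\tag{3.5}$$

*Step 2. A mean value property.* Let $\mathcal N$ be the algebra of those $b\in\mathcal D_{p_1}$ which are block triangular with respect to the dyadic intervals of length $2^{p_0}$. Equivalently, $b=\mathbb E_{p_0}b+\sum_{p_0\le p<p_1}b_p$. We claim that
$$|\langle(b-\mathbb E_{p_0}b)X_{p_1},\psi\rangle|\le1/10\qquad(b\in\mathcal N,\ \|b\|\le1).\tag{3.6}$$

Fix $p\in[p_0,p_1)$, and consider the forward family
$$Z_m(i)=T^{t_m(i)-s_p(i)}(b_pX_p)(i)\qquad(o\le m<o+n).$$
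We have $\|Z_o\|\le c$. For $m>p$, the entries $(i,j)$ of $b_p$ satisfy $t_m(i)=t_m(j)$ and $s_p(i)=t_p(j)$, so $Z_m=b_pX_m$. Consequently
$$\langle Z_o,\psi_{o,J^+}\rangle=\langle b_pX_{p_1},\psi\rangle.$$

For $m<p$, the entries $(i',i)$ of $a_m$ satisfy $t_m(i)=s_m(i')$ and $s_p(i)=s_p(i')$. Therefore $\langle a_mZ_m,Y_m\rangle=\langle a_mb_pX_p,Y_p\rangle$. By (3.1), $\|\sum_{m\in J^-}a_m\|\le2$. Since $|J^-|\ge 40LW$, this gives
$$|\langle Z_o,\psi_{o,J^-}\rangle|\le\frac2{\kappa|J^-|}\le\frac1{20W}.$$
With (3.3) we get $|\langle b_pX_{p_1},\psi\rangle|\le\frac1{20W}+c\varepsilon=\frac1{10W}$. Summing over $p$ proves (3.6).

*Step 3. Small projections.* Cut the window into blocks $I=[p,p+L)$. For each block put
$$\Sigma_I=\sum_{m\in I}\mathbb E_p(a_m^*a_m),\qquad e^I=1_{(\eta,\infty)}(\Sigma_I)\in\mathcal D_p.$$
Let $m\in I$. We have $a_m^*a_m\in\mathcal D_m$, and every positive $x\in\mathcal D_m$ satisfies $x\le2^{m-p}\mathbb E_px$. Taking $x=(1-e^I)a_m^*a_m(1-e^I)$, we obtain
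$$\|a_m(1-e^I)\|\le(2^L\eta)^{1/2}=\theta/L.\tag{3.7}$$

If $Q$ is the projection onto a dyadic interval of length $2^{p_0}$, then the $a_mQ$ with $m\ge p_0$ are the restrictions of $aQ$ to disjoint sets of rows. Hence $\sum_{m\ge p_0}\mathbb E_{p_0}(a_m^*a_m)\le1$, and so $\sum_I\mathbb E_{p_0}e^I\le1/\eta$. At least half of the $W/L$ blocks therefore satisfy
$$\langle\mathbb E_{p_0}(e^I)X_{p_1},X_{p_1}\rangle\le\frac{2L}{W\eta}\le\frac1{10^4c^4}.\tag{3.8}$$

*Step 4. These projections miss a fixed part of $X$.* We use a matrix form of the classical analytic cut-off (Havin's lemma). Let $I$ satisfy (3.8), and put $e=e^I$ and $t=100c^2$. The element
$$h=\mathbb E_{p_0}e+2\sum_{p_0\le m<p_1}e_m$$
of $\mathcal N$ has real part $e$. So $b=(1+th)^{-1}$ exists, belongs to $\mathcal N$, and satisfies $b(1+te)b^*=\operatorname{Re}b$. It follows that $\|b\|\le1$ and $\|be\|\le1/(10c)$.

Since $\mathbb E_{p_0}$ is multiplicative on $\mathcal N$, we have $\mathbb E_{p_0}b=(1+t\mathbb E_{p_0}e)^{-1}$. Thus $(1-\mathbb E_{p_0}b)^2\le t\,\mathbb E_{p_0}e$, and (3.8) gives $\|(1-\mathbb E_{p_0}b)X_{p_1}\|\le1/(10c)$.

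Now insert
$$1=(1-\mathbb E_{p_0}b)+(\mathbb E_{p_0}b-b)+be+b(1-e)$$
into (3.5). By the preceding bounds and (3.6), each of the first three terms contributes at most $1/10$. Hence $\|(1-e)X_{p_1}\|\ge1/(5c)$.

For $m\in I$ we have $(1-e)X_{p_1}=R_{p_1m}(1-e)X_m$, so $\|(1-e)X_m\|\ge1/(5c^2)$. Therefore
$$\|eX_m\|\le\Big(1-\frac1{25c^4}\Big)^{1/2}\le1-2\theta\qquad(m\in I).$$
The family $(eX_m)_{m\in I}$ is forward. By (3.2), (3.7) and $\kappa L\ge1$,
$$|\Lambda(I)|\le(1-2\theta)\kappa L+\theta\le(1-\theta)\kappa L.$$
This holds for at least half of the blocks in each window of $J^0$, and (3.4) follows. ∎

**Proof of Theorem 1.2.** Put $L_0=\lceil K_2c\rceil$ and $L_{k+1}=n(L_k)$. Since $L_k\ge2^k$, induction gives $\kappa(L_k)\le(1-\delta)^k$. If $L_{k+1}\le n<L_{k+2}$, then
$$\kappa(n)\le\kappa(L_k)+L_k/n\le2(1-\delta)^k,\qquad\log^*n\le\log^*L_0+3(k+2).$$
Also $\delta\log^*L_0\le K$. Using $\kappa(n)\le1$ for $n<L_1$, we conclude that
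$$\kappa(n)\le K\exp\big(-\tfrac\delta3\log^*n\big)\qquad(n\ge1).\tag{3.9}$$

Let $P$ be as in the theorem. Choose $p$ with $2^p\le k_0<2^{p+1}$, and the least $r$ with $2^{r-1}\ge k_0N$. Then $n=r-p$ lies between $\log N$ and $\log N+3$. The Toeplitz matrix $a=[P_{i-j}]_{0\le i,j<2^r}$ satisfies $\|a\|\le\|P\|_\infty$ and $\mathbb E_pa=0$. So $a=\sum_{p\le m<r}a_m$.

For unit vectors $x,y\in\mathbb C^d\otimes H$, put
$$X_m(j)=2^{-(r-1)/2}\,1_{j<2^{r-1}}\,T^{t_m(j)-j}x,\qquad Y_m(i)=2^{-r/2}(T^*)^{i-s_m(i)}y.$$
These families are forward and backward respectively, and $|X|,|Y|\le c$. Since $\deg P\le2^{r-1}$,
$$\sum_{p\le m<r}\langle a_mX_m,Y_m\rangle=2^{-r+1/2}\sum_{j<2^{r-1}}\sum_{i>j}\langle(P_{i-j}\otimes T^{i-j})x,y\rangle=2^{-1/2}\langle P(T)x,y\rangle.$$
Hence $\|P(T)\|\le\sqrt2\,c^2n\kappa(n)\|P\|_\infty$. As $\log^*n\ge\log^*N-1$, the theorem follows from (3.9). ∎

## §4. Proof of Theorem 1.1

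The lower bound for $\rho$ follows from Lemma 2.1 and Corollary 2.4 with $M=N$. The upper bound for $\rho$ is Theorem 1.2 applied to $P-P(0)$, since $\omega_c(N)\ge1/K$.

For the lower bound on $\sigma$, put $s=\log^*N$ and $M=N^{22^{-s}}$. If $M<2$, the asserted bound is at most 1 when $K\ge5$, and there is nothing to prove. Otherwise Corollary 2.4 and Lemma 2.1 give an operator $T$ on a space of dimension at most $M^{1+21^s}\le N$ with
$$\|u_T\|\le c,\qquad\|u_T\|_{cb}\ge\Big(\frac{c-1}{3c}\Big)^{2s}(176A)^{-s}\log N.$$
Adding a zero summand brings the dimension to $N$.

It remains to bound $\sigma$ from above. We do so by localizing an arbitrary polynomial to bands of frequencies of ratio $8N^5$.

Let $T\in M_N$ satisfy $\|u_T\|\le c$. Replacing $T$ by $rT$ and letting $r\uparrow1$, we may assume that its eigenvalues $\lambda_1,\dots,\lambda_N$, counted with multiplicity, lie in the open disc. The Blaschke product $\Theta$ with these zeros satisfies $\Theta(T)=0$.

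The functional calculus extends to the disc algebra with norm at most $c$. Each of its $N^2$ entries is a linear functional, and so has c.b. norm at most $c$. Thus every matrix valued function $G$ with entries in the disc algebra satisfies
$$\|G(T)\|\le cN^2\|G\|_\infty.\tag{4.1}$$

Put
$$h(z)=\sum_{i=1}^N(1-\bar\lambda_iz)^{-1/2},\qquad\varphi(w)=\frac{w^3}{(1+w)^6},\qquad\chi_t=\varphi(h/t)\quad(t>0).$$
For $\operatorname{Re}w>0$ we have
$$|\varphi(w)|\le\min(|w|,|w|^{-1})^3,\qquad|w\varphi'(w)|\le3|\varphi(w)|.\tag{4.2}$$

**Lemma 4.1.** *On the unit circle, $\chi_t$ and $\bar\Theta\chi_t$ have Lipschitz constant at most $10t^2$ with respect to arc length, and $\|\chi_t\|_{L^1}\le3N^3/t^2$ for the normalized measure.*

**Proof.** Each term of $h$ has argument in $[-\pi/4,\pi/4]$, so $\sum_i|1-\bar\lambda_iz|^{-1/2}\le\sqrt2|h(z)|$. On the circle this gives
$$|h'|\le\tfrac12\sum_i|1-\bar\lambda_iz|^{-3/2}\le2|h|^3,\qquad|\Theta'|\le2\sum_i|1-\bar\lambda_iz|^{-1}\le4|h|^2.$$
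By (4.2), $|\chi_t||h|^2\le t^2$ and $|\chi_t'|\le6|\chi_t||h|^2$. The Lipschitz bounds follow.

If $|h(z)|>y$, then $|1-\bar\lambda_iz|<N^2/y^2$ for some $i$. Since $|1-re^{i\vartheta}|\ge|\vartheta|/\pi$ for $0\le r\le 1$ and $|\vartheta|\le\pi$, the set $\{|h|>y\}$ has measure at most $N^3/y^2$. Therefore
$$\|\chi_t\|_{L^1}\le\int\min(1,|h|/t)^3\le\int_0^13y^2\frac{N^3}{y^2t^2}\,dy=\frac{3N^3}{t^2}.\qquad∎$$

**Lemma 4.2.** *For every $t>0$ and every matrix polynomial $F$ with $\|F\|_\infty\le1$, we have $\|F(T)\chi_t(T)\|\le Kc^2\omega_c(N)$.*

**Proof.** Let $j=\lceil t^2N^2\rceil$. Let $\mathcal W$ be convolution with the de la Vallée Poussin kernel of order $j$. It has norm at most 3 on $L^1$ and on $L^\infty$. It preserves the frequencies $|k|\le j$ and kills those with $|k|\ge2j$. Write $F=\mathcal WF+z^jG$, where $G$ is a matrix polynomial with $\|G\|_\infty\le4$.

By Jackson's theorem and Lemma 4.1, there is a trigonometric polynomial $g$ of degree at most $j$ with $\|\bar\Theta\chi_t-g\|_\infty\le KN^{-2}$. The function $z^j\chi_t-\Theta z^jg$ lies in the disc algebra, and its value at $T$ is $T^j\chi_t(T)$. Hence $\|T^j\chi_t(T)\|\le KcN^{-2}$, and (4.1) gives $\|(z^jG\chi_t)(T)\|\le Kc^2$.

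Jackson's theorem also gives $\|\chi_t-\mathcal W\chi_t\|_\infty\le KN^{-2}$. Put $Q=(\mathcal WF)(\mathcal W\chi_t)$. Using (4.1) again, we obtain
$$\|F(T)\chi_t(T)-Q(T)\|\le Kc^2.$$

The polynomial $Q$ has degree at most $4j$, and $\|Q\|_\infty\le9$. By Lemma 4.1 each of its coefficients has norm at most $27N^3/t^2$. So the norms of the coefficients of index $k\le t^2N^{-3}$ add up to at most $9+27=36$, and these terms contribute at most $36c$ to $\|Q(T)\|$.

The rest of $Q$ has sup norm at most 45. Its frequencies lie in $[k_0,8N^5k_0]$, where $k_0=\max(1,t^2N^{-3})$. Theorem 1.2 completes the proof, because $\omega_c(8N^5)\le8\omega_c(N)$ and $\omega_c(N)\ge1/K$. ∎

We now put the pieces together. By (4.2), $\sum_{k\in\mathbb Z}|\chi_{2^kt}|\le3$ on the disc. Averaging over signs gives $\sum_k\|\chi_{2^kt}(T)x\|^2\le9c^2\|x\|^2$. Integrating over $1\le t\le2$, we get
$$\int_0^\infty\|\chi_t(T)x\|^2\frac{dt}t\le9c^2\|x\|^2.\tag{4.3}$$
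The same holds for the adjoints, and both inequalities persist for $x\in\mathbb C^d\otimes\mathbb C^N$.

The integral $\int_0^\infty\varphi(w/t)^3\,dt/t$ is analytic for $\operatorname{Re}w>0$ and constant for $w>0$. It therefore equals a numerical constant $\beta>0$. Since $h$ is bounded and bounded away from zero, $\int_0^\infty\chi_t^3\,dt/t=\beta$ with convergence in the disc algebra. Thus
$$\beta\langle F(T)x,y\rangle=\int_0^\infty\big\langle F(T)\chi_t(T)\,\chi_t(T)x,\ \chi_t(T)^*y\big\rangle\frac{dt}t.$$
Lemma 4.2, (4.3) and the Cauchy–Schwarz inequality give $\|F(T)\|\le Kc^4\omega_c(N)\|F\|_\infty$. Theorem 1.1 is proved. ∎

## §5. Quasisimilarity

A direct sum of finite dimensional examples is always quasisimilar to a contraction. To prove Theorem 1.3, we join the examples into one weighted shift with a very small commutant. Gamal' [Ga] perturbed Pisier's finite dimensional examples in another way, to obtain cyclic counterexamples which are quasisimilar to contractions.

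**Proof of Theorem 1.3.** Let $E=\ell_2$. By a *block* we mean a nilpotent weighted shift on a finite direct sum of copies of $E$, with invertible weights.

Fix $1<c'<c$. There are blocks $T_n$ with $\|u_{T_n}\|\le c'$ and $\|u_{T_n}\|_{cb}\ge n$. To get them, start from the shifts given by Lemma 2.1 and Corollary 2.4 with a constant smaller than $c'$. Enlarge the spaces $H_j$ to a common dimension, extending the weights by zero. Then perturb the weights slightly to make them invertible, and tensor with the identity of $\ell_2$. The perturbation is harmless because, for a fixed length, both norms depend continuously on the weights.

Let $T_n'$ be the block with $n$ weights, all equal to 1. Let $(e_n)$ be a sequence of rank one orthogonal projections on $E$ in which each member of a countable dense set of such projections occurs infinitely often. Put $S_n=1+ne_n$.

Arrange the blocks in the order $T_1,T_1',T_2,T_2',\dots$. Join the last space of each block to the first space of the next by an invertible weight, called a *link*. This defines a weighted shift $T$ on $\bigoplus_{j\ge0}E_j$, with $E_j=E$. Let $u_{ij}:E_j\to E_i$ be the products of its weights. We choose the links successively, subject to two conditions.

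1. For all $j$ in the block $T_n'$, the operator $u_{j0}$ is one and the same nonzero multiple of $S_n$.
2. The sum of the $\|u_{ij}\|$, over $j$ before the $k$-th link and $i$ in the block just after it, is at most $2^{-k}(c-c')$.

The first condition fixes the link entering $T_n'$ up to a scalar. The second is achieved by scaling the links down.

By the second condition, for a scalar polynomial $P$, the operator $P(T)$ differs from its block diagonal part by at most $(c-c')\|P\|_\infty$ in norm. Hence $\|u_T\|\le c$. On the other hand $\|u_T\|_{cb}=\infty$, because $P(T_n)$ is a compression of $P(T)$ for every matrix polynomial $P$.

Let $C,X,Y$ be as in the theorem, and suppose that $\Gamma=YX\ne0$. Then $\Gamma$ commutes with $T$, and $P(T)\Gamma=YP(C)X$. Since $C$ is a contraction,
$$\|P(T)\Gamma\|\le\|X\|\|Y\|\|P\|_\infty\tag{5.1}$$
for all matrix polynomials $P$.

For $|\zeta|=1$, let $U_\zeta$ act on $E_j$ as $\zeta^j$, so that $U_\zeta TU_\zeta^*=\zeta T$. Let $\Gamma_k$ be the mean of $\bar\zeta^kU_\zeta \Gamma U_\zeta^*$ over the circle. It maps $E_j$ into $E_{j+k}$, commutes with $T$, and satisfies (5.1) in place of $\Gamma$. For $k<0$ it vanishes on $E_0$, and hence on every $E_j=T^jE_0$. So $\Gamma_k\ne0$ for some $k\ge0$.

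Write $\Gamma_k|_{E_0}=u_{k0}Z$ with $Z\in B(E)$. Commutation with $T$ gives $\Gamma_k|_{E_j}=u_{j+k,0}Zu_{j0}^{-1}$. For $n\ge k$ we may take $j$ and $j+k$ in the block $T_n'$, and we find $\|S_nZS_n^{-1}\|\le\|\Gamma\|$. It follows that
$$(n+1)\|e_nZ(1-e_n)\|\le\|\Gamma\|.$$
Hence $eZ(1-e)=0$ for every rank one orthogonal projection $e$, and $Z$ is a scalar. Thus $\Gamma_k$ is a nonzero multiple of $T^k$.

By (5.1), the map $P\mapsto P(T)T^k$ is then completely bounded. Every matrix polynomial can be written as $P=\sum_{i<k}P_iz^i+z^kQ$, with $\|P_i\|\le\|P\|_\infty$ and $\|Q\|_\infty\le(k+1)\|P\|_\infty$. Therefore $\|u_T\|_{cb}<\infty$, a contradiction. ∎
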